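\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,float}
\usepackage{algorithm,algorithmic}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\alg}{\textsf{Thermo-SSTM}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\vol}{vol}

\title{\bf Acceleration Without Smoothness:\\
a $\sqrt d/K$ Rate in Linear Memory, Robust to Heavy Tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
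We show that in finite dimension momentum accelerates convex optimization with no smoothness at all. Our method is a randomized version of clipped stochastic similar triangles. It stores two vectors and spends $O(d)$ arithmetic operations per oracle call. For an $M$-Lipschitz convex function on $\R^d$ and initial distance $R$, its last iterate has error $\tO(MR\sqrt d/K)$ after $K$ iterations, with high probability. The resulting complexity $\tO(\sqrt d\,MR/\varepsilon)$ improves on the $(MR/\varepsilon)^2$ calls of the subgradient method whenever $\varepsilon\ll MR/\sqrt d$, which is the whole range where an improvement is possible. If the subgradients are stochastic, with central $\alpha$-th moment at most $\sigma^\alpha$ for some $\alpha\in(1,2]$, the error grows by the optimal statistical term $\tO(\sigma RK^{-(\alpha-1)/\alpha})$ and a dimension-dependent term of lower order in $K$. The theorem also lets subgradients grow with the objective gap, so it covers sums of $(L_0,L_1)$-smooth and nonsmooth functions. The proof replaces the descent inequality by a volume argument.
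\end{abstract}

\section{Introduction}

The assumptions needed for acceleration have been weakened steadily. Accelerated rates are known for stochastic gradients \citep{lan}, for heavy-tailed stochastic gradients \citep{gdg,sadiev}, and for $(L_0,L_1)$-smooth objectives \citep{vankov,tyurin}. \citet{source} handled the last two difficulties together using clipped stochastic similar triangles (\textsf{Clip-SSTM}). \citet{everest} then determined the dimension-free complexity of that class. Each of these analyses needs a local quadratic upper bound on the objective, which pays for the squared length of the gradient step.

A nonsmooth objective has no such bound. For $M$-Lipschitz convex functions the subgradient method uses $(MR/\varepsilon)^2$ oracle calls, and this is optimal if $d\gtrsim(MR/\varepsilon)^2$ \citep{ny,garg}. In lower dimension, cutting-plane methods use only $\tO(d)$ calls, but they maintain about $d^2$ numbers \citep{vaidya}. \citet{ws} asked how the number of calls depends on the available memory. For the closely related feasibility problem the answer is negative: with near-linear memory, the exponent $2$ essentially cannot be improved \citep{blanchard}.

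This leads to the following question.
\begin{center}
\fbox{\parbox{0.9\linewidth}{\centering\itshape
Can a momentum method that stores $O(d)$ numbers beat the $K^{-1/2}$ rate on nonsmooth convex functions, and keep this advantage under heavy-tailed noise?}}
\end{center}
We prove that it can.

\paragraph{Our contributions.}
\begin{itemize}
\item \textbf{A $1/K$ rate without smoothness.} We modify \textsf{Clip-SSTM} so that steps occur at random times, have random lengths, and are skipped more often when the momentum points downhill. With exact subgradients the method needs $\tO(\sqrt d\,MR/\varepsilon)$ calls. To our knowledge, this is the first polynomial improvement on the subgradient method at polynomial accuracy that uses linear memory. For example, at $\varepsilon=MR/d$ it needs $\tO(d^{3/2})$ calls instead of $d^2$.
\item \textbf{Heavy tails and growing subgradients.} The guarantee holds with high probability under a finite $\alpha$-th noise moment, and it requires only that subgradients at $x$ have norm at most $M_0+M_1(f(x)-f^\star)$.
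\item \textbf{A substitute for the descent inequality.} The squared step lengths, net of the energy removed by skipping, form a log-likelihood ratio up to a small error. A change of variables bounds this ratio by $\tO(d)$ over the entire run (Lemma~\ref{lem:volume}).
\end{itemize}

\paragraph{Complexity guarantees.}
Put $\kappa:=\sigma R/\varepsilon$. Theorem~\ref{thm:main} gives an $\varepsilon$-solution with probability at least $1-\delta$ after
\begin{equation}\label{eq:complexity}
\tO\Big(\sqrt d\,\Big(1+M_1R+\frac{M_0R}{\varepsilon}\Big)+\kappa^{\frac{\alpha}{\alpha-1}}+d\,\kappa\,(1+\kappa)^{\frac1{2\alpha-1}}\Big)
\end{equation}
oracle calls. The last term has order $\kappa^{2\alpha/(2\alpha-1)}$, which is below the order of the statistical term for every $\alpha\in(1,2]$. Table~\ref{tab:comparison} compares this bound with earlier ones.

\begin{table}[H]
\centering\small
\caption{Oracle calls for convex problems, without logarithmic factors. Memory is counted in real numbers, and $\kappa\ge1$ in the rows with noise.}
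\label{tab:comparison}
\begin{tabular}{llcl}
\toprule
Reference & Noise & Memory & Oracle calls\\
\midrule
\multicolumn{4}{c}{\it $(L_0,L_1)$-smooth objectives}\\
\citet{source} & $\alpha$-moment & $d$ & $(L_1R)^2+\sqrt{L_0R^2/\varepsilon}+\kappa^{\alpha/(\alpha-1)}$\\
\citet{everest} & $\alpha$-moment & $d$ & $L_1R+\sqrt{L_0R^2/\varepsilon}+\kappa^{\alpha/(\alpha-1)}$\\
\midrule
\multicolumn{4}{c}{\it $M$-Lipschitz objectives}\\
\citet{ny} & none & $d$ & $(MR/\varepsilon)^2$\\
\citet{liuzhou} & $\alpha$-moment & $d$ & $(MR/\varepsilon)^2+\kappa^{\alpha/(\alpha-1)}$\\
\citet{vaidya} & none & $d^2$ & $d$\\
\citet{mosz} & variance & $d^2$ & $d\kappa^2$\\
\textbf{This work} & none & $d$ & $\sqrt d\,MR/\varepsilon$\\
\textbf{This work} & $\alpha$-moment & $d$ & $\sqrt d\,MR/\varepsilon+\kappa^{\alpha/(\alpha-1)}+d\kappa^{2\alpha/(2\alpha-1)}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Preliminaries}

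\paragraph{Notation.}
Norms are Euclidean, $\B(x,r)$ is a closed ball, and $\clip(g,\lambda):=\min\{1,\lambda/\norm g\}\,g$. We fix a minimizer $x^\star$ of $f:\R^d\to\R$ and write $\Delta(x):=f(x)-f(x^\star)$. For a parameter $\ell\ge10$, define
\begin{equation}\label{eq:phi}
\chi(y):=\frac1{4\ell}\log\big(1+e^{4\ell y}\big),\qquad
\varphi(s):=s-\chi\big(s-\tfrac12\big)+\chi\big(-s-\tfrac12\big).
\end{equation}
The function $\varphi$ is a smooth version of clipping to $[-\frac12,\frac12]$.

\paragraph{Problem.}
We are given a point $v_0$ and bounds $\norm{v_0-x^\star}\le R$ and $\Delta(v_0)\le\bar\Delta$, with $R>0$. The objective is accessed only through stochastic subgradients $g(x,\xi)$. Function values are not used.

\paragraph{Algorithm.}
Like \textsf{Clip-SSTM}, Algorithm~\ref{alg:main} applies clipped steps to an auxiliary point $z$ and queries the oracle at a running average $x$. The new ingredient is the acceptance test in line~\ref{line:accept}. It acts as a thermostat with temperature $T$, so we call the method \alg.

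\begin{algorithm}[H]
\caption{\alg}
\label{alg:main}
\begin{algorithmic}[1]
\STATE \textbf{Input:} $v_0$, radii $R$ and $r_0$, budget $K$, weight $A(\cdot)$ with derivative $\eta(\cdot)$, clipping level $\lambda(\cdot)$, $T$, $\ell$.
\STATE Draw $x\in\B(v_0,r_0)$ and $z\in\B(v_0,R)$ uniformly and independently. Set $t=0$ and $\tau=K/4$.
\FOR{$k=1,\dots,K$}
\STATE Draw an exponential variable $w$ of mean $1/2$, and set $t^+=\min\{t+w,\tau\}$.
\STATE Set $x\leftarrow z+\big(A(t)/A(t^+)\big)^3(x-z)$ and $t\leftarrow t^+$. If $t=\tau$, leave the loop.
\STATE Take two fresh samples $G=g(x,\xi)$ and $G'=g(x,\xi')$, and an exponential variable $\zeta$ of mean $1$.
\STATE With probability $\frac12\big[1+\varphi\big(\eta(t)\ip G{z-x}/T\big)\big]$, set $z\leftarrow z-\zeta\,\eta(t)\clip(G',\lambda(t))$.\label{line:accept}
\ENDFOR
\STATE \textbf{Output:} $x_{\rm out}=x$.
\end{algorithmic}
\end{algorithm}

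\paragraph{Weight schedule.}
Given $A_0,\gamma,\bar\eta>0$, we use the deterministic weight
\begin{equation}\label{eq:weights}
A(0)=A_0,\qquad A'(t)=\eta(t):=\min\{\gamma A(t),\bar\eta\}.
\end{equation}
It grows exponentially at first and linearly afterwards. An initial geometric phase serves the same purpose in the one-phase method of \citet{source}.

\subsection{Assumptions}

\begin{assumption}[Convexity]\label{asm:convex}
The function $f$ is convex and attains its minimum. It need not be differentiable.
\end{assumption}

\begin{assumption}[Subgradient growth]\label{asm:growth}
There are $M_0>0$ and $M_1\ge0$ with $\norm g\le M_0+M_1\Delta(x)$ for all $x$ and all $g\in\partial f(x)$.
\end{assumption}

An $M$-Lipschitz function satisfies this with $M_0=M$ and $M_1=0$, and one may take $\bar\Delta=MR$. Convex $(L_0,L_1)$-smooth functions also satisfy it (Corollary~\ref{cor:sum}). Conditions of this type appear in \citet{grimmer} and in recent work of Kovalev, surveyed by \citet{everest}.

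\begin{assumption}[Stochastic oracle]\label{asm:oracle}
The map $g(x,\xi)$ is measurable, each call uses an independent $\xi$, and $g(x):=\E g(x,\xi)\in\partial f(x)$. There are $\alpha\in(1,2]$ and $0\le\sigma_1\le\sigma$ such that, for every $x$ and every unit vector $u$,
\[
\E\norm{g(x,\xi)-g(x)}^\alpha\le\sigma^\alpha,\qquad
\E|\ip{g(x,\xi)-g(x)}u|^\alpha\le\sigma_1^\alpha .
\]
\end{assumption}

The second inequality is no extra restriction, since $\sigma_1=\sigma$ is always valid.

\section{Main Results}

\subsection{High-probability rate}

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let Assumptions~\ref{asm:convex}--\ref{asm:oracle} hold, let $K\ge1$ and $\delta\in(0,1)$, and set
\begin{gather*}
\ell:=10+\log\frac K\delta,\qquad
L:=\ell+\log\Big[(1+M_1R)\Big(1+\frac{\bar\Delta}{M_0R}\Big)\Big],\qquad
T:=\frac{cR^2}{dL},\\
r_0:=\frac R{1+M_1R},\qquad
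A_0:=\frac{R^2}{\bar\Delta+M_0R},\qquad
\gamma:=\frac{c\sqrt T}{\ell^2R(1+M_1R)},\qquad
\lambda(t):=\frac{cR}{\ell^2\eta(t)},\\
\bar\eta:=c\,\min\Big\{\frac{\sqrt T}{\ell^2M_0},\ \frac R{\ell^2\sigma K^{1/\alpha}},\ \frac T{\ell\sigma_1R}\Big(\frac d{d+K}\Big)^{\frac1{2\alpha}}\Big\},
\end{gather*}
where $1/0=\infty$. Suppose that $K\ge K_0:=16L/\gamma=16c^{-3/2}\ell^2L^{3/2}\sqrt d\,(1+M_1R)$. Then \alg{} makes at most $2K$ oracle calls, and with probability at least $1-\delta$,
\begin{equation}\label{eq:rate}
\Delta(x_{\rm out})\le C\left[\ell^2\sqrt L\,\frac{M_0R\sqrt d}K
+\ell^2\,\frac{\sigma R}{K^{(\alpha-1)/\alpha}}
+\ell L\,\frac{\sigma_1Rd}K\Big(1+\frac Kd\Big)^{\frac1{2\alpha}}\right].
\end{equation}
\end{theorem}

Solving \eqref{eq:rate} for $K$ with $\sigma_1=\sigma$ gives \eqref{eq:complexity}. Throughout, $\alpha$ is fixed and $\tO$ hides powers of $\ell$ and $L$. In particular, it hides the logarithm of the initial gap bound.

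\begin{remark}[Optimality]
For accuracy of order $MR/\sqrt d$, every randomized method needs $\Omega(d)$ exact subgradients, whatever its memory \citep{garg}. Hence no bound $\tO(d^aMR/\varepsilon)$ with $a<1/2$ holds for all $\varepsilon$. The term $\kappa^{\alpha/(\alpha-1)}$ is necessary already for $d=1$ \citep{everest}. We do not claim that the last term of \eqref{eq:complexity} is optimal.
\end{remark}

\begin{remark}[Evenly spread noise]
If $\sigma_1\le\sigma/\sqrt d$, the last term of \eqref{eq:rate} costs $\tO\big(d+d(\kappa/\sqrt d)^{2\alpha/(2\alpha-1)}\big)$ calls. With $S:=\kappa^{\alpha/(\alpha-1)}$, the second summand equals $(dS^2)^{(\alpha-1)/(2\alpha-1)}\le d+S$. For Lipschitz objectives and $\varepsilon\le MR/\sqrt d$, the complexity is then simply $\tO(\sqrt d\,MR/\varepsilon+S)$.
\end{remark}

\noindent\textbf{Proof overview of Theorem~\ref{thm:main}.}

\smallskip\noindent\textbf{1) The potential and its heating term.}
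We use $V=\frac13A\,\Delta(x)+\frac12\norm{z-x^\star}^2$. First consider exact subgradients, and put
\[
s:=\eta\ip{g(x)}{z-x}/T,\qquad b:=\eta\norm{g(x)}/\sqrt T .
\]
For moderate $s$ we have $\varphi(s)\approx s$, so steps occur at rate about $1+s$. After convexity is used, the expected growth rate of $V$ is at most about
\begin{equation}\label{eq:heat}
T\big[(1+s)b^2-s^2\big].
\end{equation}
The first term is the usual squared step length. Bounding its sum by $R^2$ forces $\eta\le R/(M\sqrt K)$ and gives the rate $K^{-1/2}$. The second term is the friction created by skipping. It gives no pointwise help, since the subgradient may be orthogonal to $z-x$.

\smallskip\noindent\textbf{2) Net heating requires volume.}
The subgradient depends on $x$ alone, while $z$ is random. If the first term of \eqref{eq:heat} exceeded the second for a long time, the random step lengths would spread the law of $(x,z)$ over an ever larger volume. We make this exact with a functional $\Xi$ whose expected growth rate is about $(1+s)b^2-s^2$. Weighting trajectories by $e^\Xi$ does not increase the maximal density of $(x,z)$, apart from the Jacobian of the averaging step. So $\Xi=O(dL)$ with high probability while $(x,z)$ stays in a ball of radius $O(R)$.

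\smallskip\noindent\textbf{3) Controlling the remainder.}
In $V-T\Xi$ the two copies of \eqref{eq:heat} cancel, and three errors remain. The saturation of $\varphi$ has a favorable sign, up to $Te^{-\ell}$. The clipping error is handled as usual. Noise in the acceptance test biases the step rate, but only the square of this bias enters. One martingale inequality bounds the total by $O(R^2)$.

\smallskip\noindent\textbf{4) The rate.}
Since $T\approx R^2/d$, steps 2 and 3 give $V=O(R^2)$. Without noise, this only requires $b$ to be polylogarithmically small. So $\eta$ can be about $R/(M\sqrt d)$ however long the run is, and $\Delta(x)\lesssim R^2/(\eta K)\approx MR\sqrt d/K$. The full proof is in Appendix~\ref{app:analysis}.

\subsection{Consequences}

The first consequence shows that the method does not rely on storing real numbers exactly. As in \citet{mssv}, we count the bits retained between oracle calls. The method has free read access to its random seed, here a sequence of random variables independent of $f$.

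\begin{corollary}\label{cor:memory}
Let $f$ be convex and $M$-Lipschitz with a minimizer in $\B(v_0,R)$, let the oracle be exact, and let $0<\varepsilon\le MR$. A rounded version of \alg{} finds an $\varepsilon$-solution with probability at least $1-\delta$, using $K=\tO(\sqrt d\,MR/\varepsilon)$ calls and $O(d\log K)$ bits of memory.
\end{corollary}

For constant $\delta$ and $MR/\varepsilon\ge\sqrt d$, this is the memory of the subgradient method up to a constant factor. So in this model the subgradient method is not optimal for its memory.

\begin{corollary}\label{cor:sum}
Let $f=f_1+h$ satisfy Assumptions~\ref{asm:convex} and~\ref{asm:oracle}, where $f_1$ is convex and $(L_0,L_1)$-smooth with $L_0>0$, and $h$ is convex and $M$-Lipschitz. Only the oracle for the sum is available. For every $\varepsilon>0$, Assumption~\ref{asm:growth} holds with
\[
M_0=3M+4\sqrt{L_0\varepsilon},\qquad M_1=64L_1+4\sqrt{L_0/\varepsilon}.
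\]
Hence \eqref{eq:complexity} holds with first term $\sqrt d\,\big(1+L_1R+\sqrt{L_0R^2/\varepsilon}+MR/\varepsilon\big)$.
\end{corollary}

The gain here is in the nonsmooth part. If $h=0$, the dimension-free bounds in Table~\ref{tab:comparison} are the ones to use.

\section{Related Work}

\paragraph{Acceleration under weak assumptions.}
The $(L_0,L_1)$ condition is due to \citet{zhang}. Our starting point is \citet{source}, from which we take the clipping estimates, the localization by stopping, and the two-regime weights. Similar triangles go back to \citet{gn}, and querying at the running average of a subgradient method is analyzed by \citet{cutkosky}. Randomized smoothing \citep{duchi} reduces the number of \emph{rounds} for nonsmooth problems to $d^{1/4}MR/\varepsilon$, but it still makes $(MR/\varepsilon)^2$ calls in total.

\paragraph{Memory and oracle complexity.}
\citet{mssv} and \citet{chenpeng} show that methods with little memory need a superlinear number of calls at high accuracy. These bounds are consistent with ours. \citet{bzj} improve on the subgradient method with optimal memory when $\varepsilon\le d^{-\Omega(d)}$. The lower bound of \citet{blanchard} concerns arbitrary separation oracles. It does not apply to our method, whose analysis uses that the mean oracle response integrates to $f$ along segments.

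\paragraph{Randomized dynamics.}
Several of our ingredients come from other settings. Momentum methods driven by a Poisson clock were introduced by \citet{even}, and exponential step lengths were used by \citet{zc}. Jump rates that depend on the directional derivative are the basis of the bouncy particle sampler \citep{bps}, the subsampled zig-zag process \citep{zigzag}, and the velocity-jump processes of \citet{mrz}. Sampling at temperature $\varepsilon/d$ in order to optimize appears in \citet{kv}. Lemma~\ref{lem:volume} is an integral fluctuation inequality in the sense of \citet{seifert}. What we add is the step rule, and the use of such an inequality inside an accelerated potential. No mixing estimate is needed.

\section{Conclusion}

In dimension $d$, a clipped momentum method with two stored vectors reduces the nonsmooth part of the error at rate $\sqrt d/K$. It does so with high probability and keeps the optimal heavy-tailed statistical term, up to logarithms.

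We do not know whether linear memory allows a rate faster than $1/K$, or whether the last term of \eqref{eq:rate} can be removed. The method requires the problem parameters, and we have not optimized its constants or logarithmic factors.

\appendix

\section{Notation and Preliminary Results}

In the appendices, $\lesssim$ and $O(\cdot)$ hide absolute constants that do not depend on $c$. The constant $c$ is chosen small enough at the end. With $\chi$ and $\varphi$ from \eqref{eq:phi}, define the saturation error and its envelope by
\[
\psi(s):=s-\varphi(s)=\chi\big(s-\tfrac12\big)-\chi\big(-s-\tfrac12\big),\qquad
\bar\psi(s):=\chi\big(s-\tfrac12\big)+\chi\big(-s-\tfrac12\big).
\]

\begin{lemma}\label{lem:phi}
For all $s,y\in\R$:
\begin{enumerate}
\item[(a)] $|\varphi(s)|<\frac12$ and $|\varphi(s+y)-\varphi(s)-\varphi'(s)y|\le\ell|y|^\alpha$;
\item[(b)] $|\psi(s)|\le\bar\psi(s)\le|s|+e^{-2\ell}$;
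\item[(c)] $|\psi(s+y)-\psi(s)|\le\min\{|y|,\,(e^{4\ell|y|}-1)\bar\psi(s)\}$;
\item[(d)] $\varphi(s)\psi(s)\ge\frac15\bar\psi(s)-e^{-\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\chi(y)-\chi(-y)=y$, $0<\chi'<1$, $0<\chi''\le\ell$, $\chi'\le4\ell\chi$, and $\chi(y)\le e^{4\ell y}/(4\ell)$. The first identity gives $\varphi(s)=\chi(s+\frac12)-\chi(s-\frac12)-\frac12$. Hence $|\varphi|<\frac12$, $0\le\varphi'\le1$, and $|\varphi''|\le\ell$. The remainder in (a) is therefore at most $\min\{|y|,\ell y^2\}\le\ell|y|^\alpha$.

Part (b) follows from $|\bar\psi'|\le1$ and $\bar\psi(0)\le e^{-2\ell}$. Part (c) holds because $0\le\psi'\le1$ and $\log\chi$ is $4\ell$-Lipschitz.

In (d) we may take $s\ge0$ by symmetry, so that $\varphi(s),\psi(s)\ge0$. If $s\le\frac14$, then $\bar\psi(s)\le2\chi(-\frac14)\le e^{-\ell}$. If $s\ge\frac14$, then $\varphi(s)\ge\frac14-\chi(-\frac14)\ge\frac15$ and $\psi(s)=\bar\psi(s)-2\chi(-s-\frac12)\ge\bar\psi(s)-e^{-\ell}$.
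\end{proof}

The next estimates are standard \citep{sadiev,source}.

\begin{lemma}\label{lem:clip}
Let $\E G=g$, $\E\norm{G-g}^\alpha\le\sigma^\alpha$, and $\norm g\le\lambda/2$. Then $\theta:=\clip(G,\lambda)-g$ satisfies
\[
\norm\theta\le2\lambda,\qquad\norm{\E\theta}\le2\lambda(\sigma/\lambda)^\alpha,\qquad\E\norm\theta^2\le2\lambda^2(\sigma/\lambda)^\alpha .
\]
\end{lemma}

\begin{proof}
Clipping is nonexpansive and fixes $g$, so $\norm\theta\le\min\{2\lambda,\norm{G-g}\}$. This gives the first and third bounds. The second follows from
$\norm{\clip(G,\lambda)-G}\le(\norm{G-g}-\lambda/2)_+\le2\lambda^{1-\alpha}\norm{G-g}^\alpha$.
\end{proof}

\begin{proposition}\label{prop:martingale}
Consider a marked point process with jump times $t_j$, marks $m_j$, and bounded predictable intensity $r_t$. Let $\E_t$ denote expectation over the mark of a jump at time $t$, given the past. Let $J_t(m)$ be predictable with $|\vartheta J_t|\le1$, where $\vartheta>0$. With probability at least $1-e^{-\ell}$, for all $t$,
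\[
\sum_{t_j\le t}J_{t_j}(m_j)\le\int_0^tr_u\,\E_u[J_u+\vartheta J_u^2]\,du+\frac\ell\vartheta .
\]
\end{proposition}

\begin{proof}
The process $\exp\big(\vartheta\sum_{t_j\le t}J_{t_j}(m_j)-\int_0^tr_u\E_u[e^{\vartheta J_u}-1]\,du\big)$ is a nonnegative local martingale starting at $1$ \citep[Chapter VIII]{bremaud}. Apply the maximal inequality for nonnegative supermartingales, and use $e^y-1\le y+y^2$ for $|y|\le1$.
\end{proof}

\section{High-Probability Analysis}
\label{app:analysis}

We work under the hypotheses of Theorem~\ref{thm:main}. Ignore for now the cap $K$ and the final time $\tau$, and interpolate the algorithm in continuous time. This gives a right-continuous Markov process $(x_t,z_t)$.

We call the iterations \emph{ticks} and the accepted steps \emph{jumps}. Ticks form a Poisson process of rate $2$, and a rejected tick does not change the trajectory. Between jumps, $z$ is constant and
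\begin{equation}\label{eq:flow}
\dot x=3(\eta/A)(z-x).
\end{equation}
In state $(t,x,z)$, jumps occur with intensity
\[
r(t,x,z):=1+\E_\xi\,\varphi\big(\eta(t)\ip{g(x,\xi)}{z-x}/T\big)\in(\tfrac12,\tfrac32).
\]
A jump replaces $z$ by $z-\zeta\eta n$, where $n=\clip(G',\lambda)$ is independent of $\zeta$. The law $Q_{t,x}$ of $n$ does not depend on $z$, because the acceptance test uses a separate sample. Put
\[
\theta:=n-g(x),\qquad s(t,x,z):=\frac{\eta(t)\ip{g(x)}{z-x}}T,\qquad r^\circ:=1+\varphi(s).
\]
Thus $r^\circ$ is the intensity that exact subgradients would give.

Let $t_1<t_2<\cdots$ be the jump times. Define
\begin{align*}
V(t)&:=\tfrac13A(t)\Delta(x_t)+\tfrac12\norm{z_t-x^\star}^2,\\
\Xi(t)&:=\int_0^t(r-1)\,du+\sum_{t_j\le t}\Big[\log\frac{r^\circ}r-\int_0^{\zeta}\varphi\big(s(t_j,x,z-v\eta n)\big)\,dv\Big].
\end{align*}
In each summand, $(x,z)$ is the state just before the jump and $(\zeta,n)$ is the mark of that jump.

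The first lemma is the volume bound. It uses no regularity of $g(\cdot)$ beyond measurability.

\begin{lemma}\label{lem:volume}
Let $B_0:=\B(v_0,r_0)\times\B(v_0,R)$. For every measurable $B\subset\R^{2d}$,
\[
\E\sum_{j\ge1}e^{\Xi(t_j)}\,\mathbf 1\{t_j\le\tau,\ (x_{t_j},z_{t_j})\in B\}
\le\tau\Big(\frac{A(\tau)}{A_0}\Big)^{3d}\frac{\vol B}{\vol B_0}.
\]
\end{lemma}

Call a state \emph{regular} if $\norm{x-x^\star}\le4R$, $\norm{z-x^\star}\le4R$, and $\Delta(x)\le24R^2/A(t)$. We abbreviate $g=g(x)$ and $\Delta=\Delta(x)$.

\begin{lemma}\label{lem:local}
In a regular state,
\begin{gather}
\eta\norm g\le\frac{25c\sqrt T}{\ell^2},\qquad
\eta\Delta\lesssim\frac{cR^2}{\ell^2},\qquad
T\bar\psi(s)\lesssim\frac{cR^2}{\ell^2},\label{eq:local1}\\
\eta\norm\theta\le\frac{2cR}{\ell^2},\qquad
\eta\norm{\E\theta}\le\frac{2cR}{\ell^2K},\qquad
\eta^2\,\E\norm\theta^2\le\frac{2c^2R^2}{\ell^4K},\label{eq:local2}\\
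|r^\circ-r|\le8c\sqrt{d/(d+K)}.\label{eq:local3}
\end{gather}
\end{lemma}

The last lemma shows that $V-T\Xi$ has almost no upward drift.

\begin{lemma}\label{lem:drift}
Let $Z:=V-T\Xi$ and $\vartheta:=\ell/R^2$. Between jumps, $Z$ is absolutely continuous, and almost everywhere its derivative is
\[
a:=\tfrac13\eta\Delta+T\psi(s)+T(r^\circ-r).
\]
In each regular state there is a function $J$ of the mark $(\zeta,n)$ such that the jump of $Z$ is at most $J$ whenever $\zeta\le\ell$, and
\[
|\vartheta J|\le1,\qquad a+r\,\E[J+\vartheta J^2]\le R^2/K .
\]
\end{lemma}

\subsection{Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:volume}]
Let $F\ge0$ be a measurable function of the state. Start the process at $(t,x,z)$ and run it through its next jump. Let $(\mathcal QF)(t,x,z)$ be the expectation of $F$ at the new state, weighted by the exponential of the increment of $\Xi$. If the waiting time is $w$, the new state is
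\[
t'=t+w,\qquad x'=z+\big(A(t)/A(t')\big)^3(x-z),\qquad z'=z-\zeta\eta n,
\]
where $\eta=\eta(t')$. The density of $w$ is $r(t',x',z)\exp(-\int_t^{t'}r\,du)$, and the density of $\zeta$ is $e^{-\zeta}$. Multiplying by the weight cancels every occurrence of $r$:
\[
(\mathcal QF)(t,x,z)=\int_0^\infty\!dw\,e^{-w}\!\int Q_{t',x'}(dn)\int_0^\infty\!d\zeta\;
r^\circ(t',x',z)\,e^{-\int_0^\zeta r^\circ(t',x',z-v\eta n)\,dv}\,F(t',x',z').
\]

Integrate over $(x,z)$ and use Tonelli's theorem. For fixed $w$ and $z$, change the variable $x$ to $x'$. This contributes the factor $(A(t')/A(t))^{3d}$. Next, for fixed $w,x',n,\zeta$, change $z$ to $z'$, which is a translation. With $h(v):=r^\circ(t',x',z'+v\eta n)$, the integral over $\zeta$ becomes
\[
\int_0^\infty h(\zeta)\,e^{-\int_0^\zeta h(v)\,dv}\,d\zeta\le1 .
\]
Therefore
\begin{equation}\label{eq:onestep}
\iint(\mathcal QF)(t,x,z)\,dx\,dz\le\int_0^\infty e^{-w}\Big(\frac{A(t+w)}{A(t)}\Big)^{3d}\iint F(t+w,x',z')\,dx'\,dz'\,dw .
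\end{equation}

The initial pair has density at most $1/\vol B_0$. Let $S_j$ be the $j$-th point of a Poisson process of rate $1$. The Markov property and $j$ applications of \eqref{eq:onestep} give
\[
\E\big[e^{\Xi(t_j)}F(t_j,x_{t_j},z_{t_j})\big]=\E\big[(\mathcal Q^jF)(0,x_0,z_0)\big]
\le\frac1{\vol B_0}\,\E\Big[\Big(\frac{A(S_j)}{A_0}\Big)^{3d}\iint F(S_j,x,z)\,dx\,dz\Big].
\]
Take $F=\mathbf 1\{t\le\tau,\ (x,z)\in B\}$ and sum over $j$, using $\sum_j\mathbb P(S_j\le\tau)=\tau$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Since $\eta\le\gamma A$, we have $\eta\Delta\le24\gamma R^2\le24cR^2/\ell^2$. Assumption~\ref{asm:growth} then gives
\[
\eta\norm g\le\bar\eta M_0+24\gamma M_1R^2\le25c\sqrt T/\ell^2 .
\]
By Lemma~\ref{lem:phi}(b) and $\norm{z-x}\le8R$, we have $T\bar\psi(s)\le8R\eta\norm g+Te^{-2\ell}$. This proves \eqref{eq:local1}.

For small $c$ we have $\sqrt T\le R/50$, and so $\norm g\le\lambda/2$. The second entry in the definition of $\bar\eta$ gives $(\sigma/\lambda)^\alpha\le1/K$. Since $\eta\lambda=cR/\ell^2$, Lemma~\ref{lem:clip} proves \eqref{eq:local2}.

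Finally, $Y:=\eta\ip{g(x,\xi)-g}{z-x}/T$ has mean zero, and $r-r^\circ=\E[\varphi(s+Y)-\varphi(s)]$. By Lemma~\ref{lem:phi}(a) and the third entry in the definition of $\bar\eta$,
\[
|r-r^\circ|\le\ell\,\E|Y|^\alpha\le\ell\Big(\frac{8\bar\eta\sigma_1R}T\Big)^\alpha
\le\ell\Big(\frac{8c}\ell\Big)^\alpha\sqrt{\frac d{d+K}}\le8c\sqrt{\frac d{d+K}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
\emph{Between jumps.} The point $x$ moves along a segment, so $\frac d{dt}f(x)=\ip g{\dot x}$ almost everywhere, for any choice of subgradients. By \eqref{eq:flow}, $\dot V=\frac13\eta\Delta+Ts$. Subtracting $T\dot\Xi=T(r-1)$ gives $a$.

\emph{At a jump.} Put $q:=\eta^2\ip gn/T$, so that $s(t,x,z-v\eta n)=s-vq$. The jump of $V$ is
\[
-\zeta\eta\ip n{z-x^\star-\tfrac12\zeta\eta n}
=-\zeta\eta\ip g{x-x^\star}-T\!\int_0^\zeta(s-vq)\,dv
-\zeta\eta\ip\theta{z-x^\star-\tfrac12\zeta\eta g}+\tfrac12\zeta^2\eta^2\norm\theta^2 .
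\]
Convexity gives $\ip g{x-x^\star}\ge\Delta$. Hence the jump of $Z$ is at most
\begin{equation}\label{eq:jump}
-\zeta\eta\Delta-T\!\int_0^\zeta\psi(s-vq)\,dv-T\log\frac{r^\circ}r
-\zeta\eta\ip\theta{z-x^\star-\tfrac12\zeta\eta g}+\tfrac12\zeta^2\eta^2\norm\theta^2 .
\end{equation}

Suppose that $\zeta\le\ell$, and let $b:=\eta\norm g/\sqrt T\le25c/\ell^2$. Then $|q|\le b\,(b+\eta\norm\theta/\sqrt T)$. We apply Lemma~\ref{lem:phi}(c) for $0\le v\le\zeta$ in two cases.
\begin{itemize}
\item If $\eta\norm\theta\le\sqrt T$, then $4\ell v|q|\le8\ell^2b\le200c$. So $|\psi(s-vq)-\psi(s)|\le400c\,\bar\psi(s)$.
\item If $\eta\norm\theta>\sqrt T$, then $|q|\le2b\,\eta^2\norm\theta^2/T$. So $|\psi(s-vq)-\psi(s)|\le v\eta^2\norm\theta^2/T$.
\end{itemize}
Put $\bar\zeta:=\min\{\zeta,\ell\}$. In both cases \eqref{eq:jump} is at most $J:=J_1+J_2+J_3+J_4$, where
\begin{align*}
J_1&:=-\bar\zeta\eta\Delta,&
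J_2&:=\bar\zeta\,T\big(-\psi(s)+400c\,\bar\psi(s)\big),\\
J_3&:=-T\log(r^\circ/r),&
J_4&:=-\bar\zeta\eta\ip\theta{z-x^\star-\tfrac12\bar\zeta\eta g}+\bar\zeta^2\eta^2\norm\theta^2 .
\end{align*}
Write $D:=r^\circ-r$. Then $|J_3|\le2T|D|$. By \eqref{eq:local1} and \eqref{eq:local2}, $|J_4|\lesssim\bar\zeta R\eta\norm\theta$. Lemma~\ref{lem:local}, together with $\bar\zeta\le\ell$ and $\vartheta T\le c$, now gives $|\vartheta J_i|\lesssim c$ for each $i$. Thus $|\vartheta J|\le1$.

\emph{The drift.} We use $J^2\le4\sum_iJ_i^2$ and set $I_i:=r\,\E[J_i+4\vartheta J_i^2]$. Note that $\E\bar\zeta=1-e^{-\ell}$ and $\E\bar\zeta^2\le2$.

First, $r\ge\frac12$ and $\vartheta\eta\Delta\lesssim c$, so
\[
\tfrac13\eta\Delta+I_1\le\eta\Delta\Big[\tfrac13-r\big(1-e^{-\ell}-O(c)\big)\Big]\le0 .
\]
Second, $1-r=D-\varphi(s)$, $|D|\le8c$, and $\vartheta T\bar\psi(s)\lesssim c$. By Lemma~\ref{lem:phi}(d),
\[
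T\psi(s)+I_2\le T\Big[-\varphi(s)\psi(s)+\big(2e^{-\ell}+O(c)\big)\bar\psi(s)\Big]\le Te^{-\ell}\le\frac{cR^2}K .
\]
Third, $\log(r^\circ/r)\ge D/r^\circ$. By \eqref{eq:local3},
\[
TD+I_3\le\frac{TD^2}{r^\circ}+24\,\vartheta T^2D^2\lesssim TD^2\lesssim\frac{Td}K\le\frac{cR^2}K .
\]
Fourth, $\bar\zeta$ and $\theta$ are independent. By \eqref{eq:local2},
\[
I_4\lesssim R\eta\norm{\E\theta}+\ell\,\eta^2\E\norm\theta^2\lesssim\frac{cR^2}K .
\]
The sum of these four bounds is at most $R^2/K$ for small $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Initialization and weights.} We have $M_1r_0\le1$. Assumption~\ref{asm:growth} and Gr\"onwall's inequality on the segment $[v_0,x_0]$ give $\Delta(x_0)\le e(\bar\Delta+M_0R)$. Both $x_0$ and $z_0$ are within $2R$ of $x^\star$. Hence $V(0)\le3R^2$.

Since $\bar\eta\le R/M_0$, we have $\bar\eta/A_0\le1+\bar\Delta/(M_0R)$. Therefore
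\begin{equation}\label{eq:Aupper}
A(\tau)/A_0\le1+\bar\eta\tau/A_0\le e^L .
\end{equation}
Also $1/\gamma\le K$, so $\bar\eta/(\gamma A_0)\le e^L$. The exponential phase of \eqref{eq:weights} thus ends by time $L/\gamma\le K/16$, and
\begin{equation}\label{eq:Alower}
A(\tau)\ge\bar\eta K/8 .
\end{equation}

\emph{Stopping.} Let $\rho:=\inf\{t:V(t)\ge8R^2\}$. For $t\le\rho$, the state $(t,x_t,z_{t-})$ is regular. Indeed, the bounds on $z$ and $\Delta$ follow from $V\le8R^2$, and $x_t$ is a convex combination of $x_0$ and earlier values of $z$.

Each of the following four events fails with probability at most $\delta/4$.
\begin{enumerate}
\item[(i)] Fewer than $K$ ticks occur in $[0,\tau]$. Their number is Poisson with mean $K/2$, so the failure probability is at most $(e/4)^{K/2}\le e^{-\ell}$, because $K\ge16\ell$.
\item[(ii)] Each of the first $K$ jumps has $\zeta\le\ell$ and waiting time at most $2\ell$. Since $r\ge\frac12$, the failure probability is at most $2Ke^{-\ell}$.
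\item[(iii)] The conclusion of Proposition~\ref{prop:martingale} holds for $\vartheta=\ell/R^2$ and the function $J\,\mathbf 1\{t\le\rho\}$, with $J$ from Lemma~\ref{lem:drift}.
\item[(iv)] We have $\Xi(t_j)\le5dL$ for every $t_j\le\tau$ such that $(x_{t_j},z_{t_j})\in B:=\B(x^\star,5R)^2$. Here $\vol B/\vol B_0=(25(1+M_1R))^d\le e^{dL}$. By Lemma~\ref{lem:volume}, \eqref{eq:Aupper}, and Markov's inequality, the failure probability is at most $\tau e^{-dL}\le Ke^{-\ell}$.
\end{enumerate}

\emph{The potential stays bounded.} Suppose that (i)--(iv) hold, and let $t\le\min\{\rho,\tau\}$. By (i)--(iii) and Lemma~\ref{lem:drift},
\[
Z(t)\le V(0)+\tau R^2/K+R^2\le5R^2 .
\]
Every jump up to time $t$ starts from a regular state and moves $z$ by at most $\ell\eta\lambda\le R$. So it ends in $B$, and (iv) applies. Between jumps $|\dot\Xi|\le\frac12$, so (ii) gives $\Xi(t)\le5dL+\ell\le6dL$. Consequently
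\[
V(t)=Z(t)+T\Xi(t)\le5R^2+6cR^2\le6R^2 .
\]
If $\rho\le\tau$, right-continuity would give $V(\rho)\ge8R^2$. Hence $\rho>\tau$.

By (i), the algorithm outputs $x_\tau$. Using \eqref{eq:Alower},
\[
\Delta(x_{\rm out})\le\frac{24R^2}{A(\tau)}\le\frac{192R^2}{\bar\eta K}.
\]
Substituting the three entries of $\bar\eta$ gives the three terms of \eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:memory}]
Take $M_0=M$, $M_1=\sigma=0$, and $\bar\Delta=MR$. One oracle call supplies both $G$ and $G'$. Partition $\R^{2d}$ into cubes of diameter $\varrho:=cR/K^2$. After every jump, replace $(x,z)$ by a uniformly random point of its cube.

Averaging $F$ over cubes does not change $\iint F$. So \eqref{eq:onestep} and Lemma~\ref{lem:volume} hold unchanged. In the proof of Theorem~\ref{thm:main}, stop also at the $K$-th tick. All roundings together move $x$ by at most $K\varrho\le cR$. Enlarging the radii in the definitions of regular states and of $B$ to allow for this changes only absolute constants.

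Since $A(\tau)M\le(1+K)R$, one rounding increases $V$ by $O(KR\varrho)$. The total increase is $O(K^2R\varrho)=O(c)R^2\le R^2$. We obtain $V\le7R^2$ in place of $V\le6R^2$, which still implies $\rho>\tau$ and \eqref{eq:rate}.

Between calls, the method keeps the cube of the last rounding, the index of that tick, and the index of the current tick. The seed supplies the initial pair, the waiting times, the step lengths, the uniform variables for the acceptance tests, and the positions within cubes. These data determine the current state. On the success event all cubes lie within $O(R)$ of $(v_0,v_0)$, and the method aborts otherwise. As $K\ge\sqrt d$, a cube is described by $O(d\log K)$ bits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sum}]
Let $p:=\norm{\nabla f_1(x)}$. By \citet[Lemma~1]{source}, whenever $L_1\norm u\le1$,
\[
f_1(x+u)\le f_1(x)+\ip{\nabla f_1(x)}u+2(L_0+L_1p)\norm u^2 .
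\]
Suppose that $p>2M$. Take $u$ in the direction $-\nabla f_1(x)$, of length $\beta:=p/(8(L_0+L_1p))$. Then
\[
f(x+u)\le f(x)-\beta(p-p/4-M)\le f(x)-\beta p/4 .
\]
It follows that $p^2\le32(L_0+L_1p)\Delta(x)$, so $p\le\max\{8\sqrt{L_0\Delta(x)},\,64L_1\Delta(x)\}$. Whether or not $p>2M$, every $g\in\partial f(x)$ therefore satisfies
\[
\norm g\le p+M\le3M+8\sqrt{L_0\Delta(x)}+64L_1\Delta(x).
\]
The claim follows from $2\sqrt{\Delta(x)}\le\sqrt\varepsilon+\Delta(x)/\sqrt\varepsilon$.
\end{proof}

\end{document}
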